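\documentclass[a4paper,10pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\setenumerate[0]{label=(\alph*)}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\cL}{\mathcal{L}}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}

\title{Sharp Thresholds for Dynamic Matching in Near-Linear Workspace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $(1-\eps)$-approximate maximum matching can be maintained in polylogarithmic amortized time when edges are only deleted. When edges are also inserted, the classical algorithms achieve ratio $1/2$ in polylogarithmic time, ratio $2/3-\eps$ in time $O(\sqrt n)$, and ratio $1-\eps$ in time $O(n)$. Whether these three barriers are real is a central question about dynamic matching.

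We show, unconditionally, that all three are real for algorithms that have read-only random access to the graph and $n\cdot\poly(\log n)$ bits of workspace. Every constant ratio above $1/2$ requires amortized update time $n^{\Omega(1)}$. Every ratio above $7/11$ requires $n^{1/2-o(1)}$, and every ratio above $2/3$ requires $n^{1-o(1)}$. In the same workspace we achieve ratios $1/2-\eps$, $2/3-\eps$ and $1-\eps$ in bipartite graphs with update times $\Ot(1)$, $\Ot(\sqrt n)$ and $\Ot(n)$. Finally, we show that decremental $(1-\eps)$-approximate matching in general graphs still takes only polylogarithmic amortized time in this workspace. Thus, in this model, the decremental and fully dynamic problems are separated by a factor of $n^{1-o(1)}$.
\end{abstract}

\section{Introduction}

A dynamic matching algorithm keeps a large matching of an $n$-vertex graph $G$ while an adversary modifies its edges. It has \emph{ratio} $\alpha$ if its matching has size at least $\alpha\cdot\mu(G)$, where $\mu(G)$ is the size of a maximum matching. The adversary may only delete edges in the \emph{decremental} setting, and may both insert and delete them in the \emph{fully dynamic} setting.

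The decremental problem is well understood. Ratio $1-\eps$ is achievable in polylogarithmic amortized time. This was proved for bipartite graphs by Bernstein, Probst Gutenberg and Saranurak \cite{BPS20} and for general graphs by Assadi, Bernstein and Dudeja \cite{ABD22}, and the dependence on $\eps$ was later made polynomial \cite{CST25}.

These works were motivated by the difficulty of the fully dynamic problem, which has three landmarks. Ratio $1/2$ takes polylogarithmic time \cite{BGS11,Sol16}. Ratio $2/3-\eps$ takes time $O_\eps(m^{1/4})\le O_\eps(\sqrt n)$ \cite{BS15}. Ratio $1-\eps$ takes time $O_\eps(\sqrt m)\le O_\eps(n)$ \cite{GP13}. Later work has interpolated between these points \cite{BK22}, shaved subpolynomial factors \cite{ABKL23,Liu24}, and related the update time to Ruzsa--Szemer\'edi graphs \cite{BG24,AKK25}. Evidence that the landmarks are optimal has been harder to find. The lower bounds of \cite{HKNS15,Liu24} are conditional, and they concern exact matchings or polynomially small $\eps$.

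We prove that the landmarks are optimal for algorithms with small workspace. The graph is kept in a standard read-only representation that supports adjacency list and adjacency matrix probes. The algorithm has $S$ bits of its own, in which it also stores its matching. Section~\ref{sec:prelim} gives the details. A bounded-space dynamic model was recently proposed by Aryanfard, Henzinger, Kuszmaul, Nogler and Vassilevska Williams \cite{AHKNV26}, who study connectivity. For matching, the natural budget is $S=n\cdot \poly(\log n)$, as in semi-streaming.

\begin{theorem}\label{thm:lower}
Let $\alpha$ be a constant and let $S\le n^{1+o(1/\log\log n)}$. Consider a randomized fully dynamic algorithm for bipartite graphs that has ratio $\alpha$ against an oblivious adversary and uses $S$ bits of workspace. Its amortized update time is at least
\begin{enumerate}
\item $n^{\Omega_\alpha(1)}$ if $\alpha>1/2$;
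\item $n^{1/2-o(1)}$ if $\alpha>7/11$;
\item $n^{1-o(1)}$ if $\alpha>2/3$.
\end{enumerate}
These bounds count only probes to the graph. All other computation is free.
\end{theorem}

The classical algorithms keep their own structures on all the edges. One might therefore suspect that small workspace makes every ratio hard. It does not.

\begin{theorem}\label{thm:upper}
For every $\eps\in(0,1/2)$ there are randomized fully dynamic algorithms with $\Ot(n)$ bits of workspace that have
\begin{enumerate}
\item ratio $1/2-\eps$ and amortized update time $\Ot(1)$ in bipartite graphs;
\item ratio $2/3-\eps$ and amortized update time $\Ot(\sqrt n)$ in bipartite graphs;
\item ratio $1-\eps$ and amortized update time $\Ot(n)$ in general graphs.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:dec}
For every $\eps\in(0,1/2)$ there is a randomized decremental algorithm for general graphs with ratio $1-\eps$, total update time $\Ot(m)$ and $\Ot(n)$ bits of workspace.
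\end{theorem}

Here $\Ot$ hides $\poly(\log n,1/\eps)$, and all four algorithms succeed with high probability against an adaptive adversary. For bipartite graphs and $\Ot(n)$ workspace, we obtain the following amortized complexities.
\begin{center}
\begin{tabular}{l|cccc}
constant ratio $\alpha$ in & $(0,1/2)$ & $(1/2,7/11]$ & $(7/11,2/3)$ & $(2/3,1)$\\ \hline
fully dynamic & $\Ot(1)$ & $n^{\Theta_\alpha(1)}$ & $n^{1/2\pm o(1)}$ & $n^{1\pm o(1)}$\\
decremental & $\Ot(1)$ & $\Ot(1)$ & $\Ot(1)$ & $\Ot(1)$
\end{tabular}
\end{center}
So $1/2$ is the exact threshold for polylogarithmic time, and $2/3$ is the exact threshold for truly sublinear time. We also show that the amortization in Theorem~\ref{thm:dec} is necessary: in this workspace, some single deletion must cost $n^{1-o(1)}$ (Corollary~\ref{cor:worst}).

We do not settle the problem for algorithms with unrestricted memory. Our lower bounds say nothing about an algorithm that has room for its own copy of the graph. We also leave open the exact exponent for ratios in $(1/2,7/11]$.

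\section{High-Level Overview}

\subsection{Previous Techniques}

\paragraph*{Streaming lower bounds.} Goel, Kapralov and Khanna \cite{GKK12} used the Ruzsa--Szemer\'edi graphs of \cite{FLN02} to rule out ratios above $2/3$ for single-pass semi-streaming algorithms. Assadi, Jiang and Xiang \cite{AJX26a,AJX26b} recently lowered this to $1/2$, using constant-size objects called \emph{blueprints}. Their hard graphs arrive in layers. Only a tiny fraction of each layer turns out to be useful, and the algorithm learns which fraction after the layer has gone by. This alone says nothing about our model. The layers have $n^{1+o(1)}$ edges, so a dynamic algorithm can reread them every $\eps n$ updates at amortized cost $n^{o(1)}$.

\paragraph*{Congestion balancing.} The decremental algorithm of \cite{ABD22} samples edges according to capacities and matches the sample. If the matching is small, it raises the capacities of the edges that a dual solution leaves uncovered. It stores one capacity per edge.

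\subsection{Our Contribution: Making the Past Expensive to Reread}

\paragraph*{Lower bounds.} We bury each layer among dummy edges that have a small vertex cover. Such edges are a familiar device in sublinear-time lower bounds \cite{PR07}. In the dynamic setting they raise two difficulties.
\begin{enumerate}
\item Inserting dummy edges gives an amortized algorithm time to read everything. We therefore use nested loops. Each layer stays in the graph while the later layers are replaced $g$ times, and it has $g$ times as many dummy edges as the next layer. During one replacement, the algorithm can read only a small fraction of it. With $k$ layers we can afford $g\approx n^{1/k}$.
\item The algorithm has already seen the layer, and its workspace can steer its probes. We run many independent futures from one workspace state. These futures need mostly different edges. A fast algorithm would thus locate more hidden edges than its workspace and probes can account for. This multi-instance argument follows the tradition of time--space tradeoffs and lower bounds with advice \cite{BC82,CGLQ20}.
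\end{enumerate}

\paragraph*{Upper bounds.} We store capacities implicitly, as a short list of dual solutions, as in Assadi's streaming algorithm \cite{Ass24}. Sampling high-capacity edges is then slow, since we cannot list them. However, there are few such edges, so their sample rarely needs refreshing. The two effects cancel.

For the fully dynamic problem we split the edges by age and keep a hierarchy of edge-degree constrained subgraphs \cite{BS15,BK22}. We cannot repair these subgraphs locally. Instead we freeze their degrees, and let the decremental algorithm keep some subgraph with almost those degrees. When it no longer can, a strongly concave potential has dropped. Strong concavity plays a similar role in \cite{CST25}.

\section{Preliminaries}\label{sec:prelim}

\paragraph*{The model.} The vertex set is fixed and the graph is simple. For bipartite graphs the two sides are given. The graph is held in a \emph{store} that consists of a list $\cL$ of the edges in order of insertion and, for each vertex, the sublist of its incident edges. A deletion marks the entries of the edge, and unmarked entries are \emph{live}. When more than half of $\cL$ is marked, the store \emph{purges} the marked entries from all lists and keeps the order of the rest. Hence $|\cL|\le 2m$, where $m$ is the current number of edges.

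A \emph{probe} reads the length of a list, reads a given entry of a list, or tests whether a given pair of vertices is an edge. The algorithm is told each update, its position in $\cL$, and whether it caused a purge. It cannot write to the store. Everything else that it remembers, including its matching, is in its $S$ bits of workspace. Our algorithms use only $\cL$, and rely on its order. Our lower bounds allow all three kinds of probes.

A fully dynamic algorithm starts from the empty graph, and update sequences have length $\poly(n)$. For the lower bounds we only assume the following of each fixed sequence of $U$ updates. The expected number of probes is at most $\tau U$. After each update, with probability at least $2/3$, the stored edge set is a matching of $G$ of size at least $\alpha\mu(G)$. The algorithm may be non-uniform and has free access to its random string.

\paragraph*{Notation.} We write $[t]=\{1,\dots,t\}$. For a tuple $a$ we write $a_{<p}=(a_1,\dots,a_{p-1})$, and $\circ$ denotes concatenation. We assume $\eps\ge 1/n$. We use K\H{o}nig's theorems: a bipartite multigraph $H$ has a vertex cover of size $\mu(H)$, and $\mu(H)$ is at least $|E(H)|$ divided by the maximum degree.

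\begin{definition}[\cite{AJX26a,AJX26b}]
A \emph{proper blueprint} with parameters $P,C$ is a matching $\mathcal E$ between a left and a right copy of $[C]^P$, partitioned into groups $\mathcal E_1,\dots,\mathcal E_P$, with the following property. For every $(a,b)\in\mathcal E_p$ and every $\zeta\in[C]^{P-p+1}$, the left vertex $a_{<p}\circ\zeta$ or the right vertex $b_{<p}\circ\zeta$ is unmatched in $\mathcal E$. Its \emph{value} is $\val=|\mathcal E|/C^P$.
\end{definition}

\begin{lemma}[{\cite[Theorem 3]{AJX26b}}]\label{lem:ajx}
There are proper blueprints with value arbitrarily close to $2/3$.
\end{lemma}

We call the number of nonempty groups the \emph{depth} of a blueprint. Our main technical theorem turns depth into an exponent.

\begin{theorem}\label{thm:depth}
Fix a proper blueprint of depth $k\ge1$, a constant $\alpha>\frac{2-2\val}{2-\val}$, and $S\le n^{1+o(1/\log\log n)}$. Every fully dynamic algorithm for bipartite graphs with ratio $\alpha$ and $S$ bits of workspace has $\tau\ge n^{1/k-o(1)}$.
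\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Part (a) follows from Lemma~\ref{lem:ajx} and Theorem~\ref{thm:depth}. For (c), take $P=1$, $C=2$ and the single edge $(1,2)$. This blueprint is proper and has depth $1$ and value $1/2$.

For (b), take $P=3$ and $C=30$. Call $a\in[30]^3$ \emph{main} if $a_1\le24$, and \emph{extra} otherwise. Match the two sets in each row below by any bijection.
\begin{center}
\begin{tabular}{llcc}
left set & right set & size of each $/\,30^3$ & group\\ \hline
main, $a_2\le15$, $a_3\le20$ & main, $a_2>15$, $a_3>10$ & $4/15$ & $\mathcal E_2$\\
main, $a_2>15$, $a_3\le10$ & extra, $a_3>10$ & $2/15$ & $\mathcal E_3$\\
extra, $a_3\le20$ & main, $a_2\le15$, $a_3>20$ & $2/15$ & $\mathcal E_3$
\end{tabular}
\end{center}
A left and a right main vertex with the same $(a_2,a_3)$ are never both matched, which is the condition for $\mathcal E_2$. For an edge $(a,b)$ of either $\mathcal E_3$ row, the matched extensions of $a_{<3}$ and of $b_{<3}$ have disjoint ranges of the third coordinate. So the blueprint is proper. It has depth $2$ and value $8/15$, which gives the ratio $7/11$.
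\end{proof}

Our algorithms use the following static subroutine.

\begin{lemma}[{\cite{DP14}; see \cite[Appendix C]{ABD22}}]\label{lem:static}
Given a graph $H$, the algorithm \textsc{Static-Match}$(H,\eps)$ runs in time $\Ot(|E(H)|+1)$ and returns a matching of size at least $(1-\eps)\mu(H)$. It also returns nonnegative values $y(v)$ on the vertices and $z(B)$ on a laminar family of odd sets, each with between $3$ and $O(1/\eps)$ vertices. All values are multiples of a fixed number $\Omega(\eps)$, and
\[
yz(uv):=y(u)+y(v)+\sum_{B\ni u,v}z(B)\ge1-\eps\ \text{ for all }uv\in E(H),\qquad
\sum_vy(v)+\sum_B\tfrac{|B|-1}2z(B)\le(1+\eps)\mu(H).
\]
\end{lemma}

\section{The Hard Update Sequence}\label{sec:hard}

Fix a proper blueprint of depth $k$ and a small constant $0<\delta<1/(2P)$. In this section and the next, $n$ tends to infinity, and the constant in $O(\delta)$ depends only on the blueprint.

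\subsection{Colourings and Vertices}

Let $h=\lceil S/(\delta n)+\log n\rceil$ and $t=Ph$. We need a short form of the colouring construction of \cite{FLN02,GKK12,AJX26a}. By Hoeffding's inequality, for some $D=O(C^2\delta^{-2}\log t)$ there are vectors $u_1,\dots,u_t\in\{\pm1\}^D$ with $|\langle u_i,u_j\rangle|\le\delta D/C$ for all $i\ne j$. Let $Z=(\mathbb Z/CD\mathbb Z)^D$. The bound on $S$ gives
\[
|Z|=t^{O(\log\log t)}=n^{o(1)}.
\]
For $z\in Z$ and $c\in[C]$, let $\chi_j(z)=c$ if $\langle z,u_j\rangle\bmod CD$ lies in $[(c-1)D,(c-\delta)D)$. If there is no such $c$, then $z$ is \emph{uncoloured} by $\chi_j$.

\begin{observation}\label{obs:colour}
The $C$ colour classes of $\chi_j$ have equal size, and together contain at least $(1-\delta)|Z|$ elements. For $c,c'\in[C]$, consider the translation $z\mapsto z'=z+(c'-c)u_i$.
\begin{enumerate}
\item If $i=j$, it maps the class $c$ of $\chi_j$ bijectively to the class $c'$.
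\item If $i\ne j$ and both $z$ and $z'$ are coloured by $\chi_j$, then they have the same colour.
\end{enumerate}
\end{observation}
\begin{proof}
For uniform $z$, the residue $\langle z,u_j\rangle$ is uniform. In (a), the translation adds $(c'-c)D$ to it. In (b), it moves it by less than $\delta D$, while residues of different colours are more than $\delta D$ apart cyclically.
\end{proof}

Each side of the graph has a \emph{cloud} for every $z\in Z^P$, with vertices numbered $1,\dots,Pw$. These are the \emph{core} vertices, and there are $N=Pw|Z|^P$ of them on each side. Every core vertex has a private \emph{leaf} on the opposite side. Let $\kappa=\lceil1/\delta\rceil$. Every nonempty group $\mathcal E_p$ has its own $N/\kappa$ \emph{dummy} vertices on each side. This makes at most $6N$ vertices. We take for $w$ the largest multiple of $\kappa$ with $6N\le n$, and leave the other vertices isolated. Then $w=n^{1-o(1)}$ and $N\ge n/12$.

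Let $g=\lfloor w^{1/k}\rfloor$. Put $g_p=g$ if $\mathcal E_p\neq\emptyset$ and $g_p=1$ otherwise, and let $R_p=\prod_{q\ge p}g_q$. For a nonempty group we have $g\le R_p\le w\le N/\kappa$.

\subsection{One Layer}\label{sec:layer}

Let $\mathcal E_p\neq\emptyset$. \emph{Layer $p$} is a random sequence of $2NR_p$ edges, which depends on indices $j_1,\dots,j_{p-1}\in[t]$.

\paragraph*{Default edges.} Give the core vertices of each side ranks $0,\dots,N-1$. For a core vertex $v$ and a \emph{slot} $r\in[R_p]$, let $d(v,r)$ be the dummy of group $p$ on the opposite side with index $(\lfloor\mathrm{rank}(v)/\kappa\rfloor+r)\bmod(N/\kappa)$. For fixed $v$ these dummies are distinct. For fixed $r$, each dummy equals $d(v,r)$ for exactly $\kappa$ vertices $v$. The layer has one position $(r,v)$ for each slot and each core vertex, ordered first by slot. By default this position holds the edge $\{v,d(v,r)\}$.

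\paragraph*{Candidates.} A \emph{label} is a pair $(e,i)$, where $e=(a,b)\in\mathcal E_p$ and $i\in[t]^P$ satisfies $i_{<p}=j_{<p}$. There are at most $\Delta:=(Ct)^P$ labels. A \emph{candidate} consists of a label, a slot $r$, a vertex $x$ of a left cloud $z$, and a vertex $y$ of a right cloud $z'$, such that
\begin{enumerate}[label=(\roman*)]
\item $\chi_{j_q}(z_q)=a_q$ for all $q<p$;
\item $z'_q=z_q+(b_q-a_q)u_{i_q}$ for all $q\in[P]$;
\item the number of $x$ in its cloud minus the number of $y$ in its cloud is $p$ modulo $P$.
\end{enumerate}
Conditions (i) and (ii) adapt the blueprint expansion of \cite{AJX26a}. A candidate uses four \emph{resources}: the two positions $(r,x)$ and $(r,y)$, and the two vertex pairs $\{x,y\}$ and $\{d(x,r),d(y,r)\}$.

Let $\ell=\lceil\log^2n\rceil$. We \emph{choose} each candidate independently with probability $\ell/(wR_p)$, which we call its \emph{mass}. A chosen candidate is \emph{realized} if no other chosen candidate shares a resource with it. For each realized candidate, we replace the edge at $(r,x)$ by the \emph{core edge} $\{x,y\}$, and the edge at $(r,y)$ by $\{d(x,r),d(y,r)\}$.

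The edges of a layer are distinct. By (iii), different layers have no edge in common. The replacements preserve degrees, so every slot contains exactly one edge at each core vertex and exactly $\kappa$ edges at each dummy of the layer.

\begin{observation}\label{obs:mass}
The candidates that use a given resource have total mass at most $\rho_p:=\kappa^2\Delta\ell/R_p=o(1)$.
\end{observation}
\begin{proof}
A position is used by at most $\Delta w$ candidates. A core pair is used by at most $\Delta R_p$, and a dummy pair by at most $\kappa^2\Delta R_p$. The bound follows since $R_p\le w$. Finally, $\Delta\ell=n^{o(1)}$ and $R_p\ge g=n^{1/k-o(1)}$.
\end{proof}

\subsection{The Schedule}

Given $j\in[t]^P$, the \emph{colour vector} of a vertex in cloud $z$ is $(\chi_{j_1}(z_1),\dots,\chi_{j_P}(z_P))$, provided that all these colours exist. A core vertex is \emph{active} if it has a colour vector and that vector is matched in the blueprint, on the same side. By Observation~\ref{obs:colour}, both sides have the same number $N^*$ of active vertices, and $N^*=(\val-O(\delta))N$.

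The adversary calls \textsc{Hard-Sequence}$(1)$. It never looks at the algorithm.

\begin{algorithm}[H]
\caption{\textsc{Hard-Sequence}$(p)$}
\begin{algorithmic}[1]
\If{$p=P+1$}
\State Join every inactive core vertex to its leaf. Call this moment a \emph{checkpoint}.
\State Delete these leaf edges.
\Else
\State If $\mathcal E_p\neq\emptyset$, draw a fresh layer $p$ for the current $j_{<p}$, and insert its edges in order.
\For{$g_p$ iterations}
\State Draw a fresh uniform $j_p\in[t]$ and call \textsc{Hard-Sequence}$(p+1)$.
\EndFor
\State If $\mathcal E_p\neq\emptyset$, delete the edges of layer $p$ in order.
\EndIf
\end{algorithmic}
\end{algorithm}

There are $\prod_{q<p}g_q$ calls with parameter $p$, and $g^k$ checkpoints. So each of the $k$ layers accounts for $4Ng^k$ updates, and the leaves account for at most as many. The number of updates is therefore
\begin{equation}\label{eq:U}
U\le4(k+1)Ng^k .
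\end{equation}

\section{Proof of Theorem~\ref{thm:depth}}

Consider a uniformly random checkpoint, and let $j$ be its vector of indices. A candidate of layer $p$ with label $(e,i)$ is \emph{exceptional} if $i_q=j_q$ for some $q\ge p$. A core edge is exceptional if the candidate that created it is. We state three lemmas and derive the theorem from them.

\begin{lemma}\label{lem:opt}
At the checkpoint, the largest matching among the active vertices has expected size at least $N^*-2\delta N$.
\end{lemma}

\begin{lemma}\label{lem:cover}
At the checkpoint, every edge between two active vertices is exceptional.
\end{lemma}

\begin{lemma}\label{lem:few}
Suppose that $\tau\le n^{1/k-\xi}$ for a constant $\xi>0$. Let $W$ be the number of exceptional edges in the algorithm's matching at the checkpoint, with $W=0$ if the stored set is not a matching of $G$. Then $\Ex W=O(\delta)N$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:depth}]
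Suppose that $\tau\le n^{1/k-\xi}$ and $n$ is large. Let $N^*-W'$ be the size of the matching in Lemma~\ref{lem:opt}, so that $W'\ge0$. By Markov's inequality, $W+W'=O(\delta)N$ with probability at least $1/2$. The algorithm is correct at the checkpoint with probability at least $2/3$. Fix an outcome in which both events hold.

Adding the leaf edges to the matching of Lemma~\ref{lem:opt} gives
\[
\mu(G)\ge2(N-N^*)+N^*-W'\ge(2-\val-O(\delta))N.
\]
By Lemma~\ref{lem:cover}, every edge that is not exceptional touches an inactive core vertex or a dummy. So the algorithm's matching has size at most
\[
2(N-N^*)+2PN/\kappa+W\le(2-2\val+O(\delta))N.
\]
For small enough $\delta$, this contradicts the ratio $\alpha$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:opt}]
Condition on $j$. For each blueprint edge $e=(a,b)$, take the candidates with label $(e,j)$ whose left vertex has colour vector $a$. By Observation~\ref{obs:colour}(a), condition (ii) maps the clouds with colour vector $a$ bijectively to those with colour vector $b$. Since $\mathcal E$ is a matching, these candidates join active vertices and have total mass exactly $\ell$ at each active vertex.

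By Observation~\ref{obs:mass}, a chosen candidate is realized with probability $1-o(1)$. So we obtain $(1-o(1))\ell N^*$ core edges in expectation. By the Chernoff bound, their maximum degree is at most $(1+\delta)\ell$ with probability $1-n^{-\omega(1)}$. K\H{o}nig's theorem gives a matching of expected size at least $(1-o(1))N^*/(1+\delta)\ge N^*-2\delta N$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Take a core edge of layer $p$ that is not exceptional. Let $(a,b)$ be the blueprint edge in its label, and suppose that both endpoints have colour vectors. By (i), (ii) and Observation~\ref{obs:colour}(a), these vectors begin with $a_{<p}$ and $b_{<p}$. By Observation~\ref{obs:colour}(b), they agree in all later coordinates. Since the blueprint is proper, one of them is unmatched.
\end{proof}

\subsection{Ingredients for Lemma~\ref{lem:few}}

The first ingredient bounds what $S$ bits of advice can do for a search.

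\begin{lemma}\label{lem:advice}
Let $X$ be a vector of independent bits, and call $\Pr[X_a=1]$ the mass of bit $a$. For each $\sigma\in\{0,1\}^S$, fix a procedure that adaptively reads bits of total mass at most $\Lambda$. Let $Y_\sigma$ be the number of distinct bits that it reads and finds equal to $1$. Then $\Ex\max_\sigma Y_\sigma\le S+2\Lambda$.
\end{lemma}
\begin{proof}
Fix $\sigma$, and track the quantity $2^{\text{ones found}}e^{-\text{mass read}}$. Reading a new bit of mass $q$ multiplies it by a factor with conditional mean $(1+q)e^{-q}\le1$. Hence $\Ex 2^{Y_\sigma}\le e^\Lambda$. By Jensen's inequality, $2^{\Ex\max_\sigma Y_\sigma}\le\sum_\sigma\Ex2^{Y_\sigma}\le2^Se^\Lambda$.
\end{proof}

The second ingredient says that a probe reveals little. Fix one copy of layer $p$, and let $X$ be the indicator vector of its chosen candidates.

\begin{lemma}\label{lem:probe}
Suppose that we know all of the adversary's random choices except $X$. While this copy of the layer is completely present, we can answer any probe by reading bits of $X$ of total mass at most $4\kappa\rho_p$.
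\end{lemma}
\begin{proof}
To \emph{resolve} a resource means to find the realized candidate that uses it, if there is one. To do so, read the bits of all candidates that use the resource. Unless exactly one is chosen, none is realized. If exactly one is chosen, read the bits of the candidates that use its other three resources. By Observation~\ref{obs:mass}, this costs mass at most $4\rho_p$.

The number of entries that each slot contributes to each list does not depend on $X$. Therefore the purge times, the list lengths, the location of each slot in each list, and all entries outside the layer do not depend on $X$. The remaining probes are answered as follows.
\begin{enumerate}
\item An entry of the layer in $\cL$, or in the list of a core vertex, is found by resolving one position $(r,v)$.
\item The entries of slot $r$ in the list of a dummy, and their order, are found by resolving the $\kappa$ positions $(r,v)$ for which $d(v,r)$ is that dummy.
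\item A core pair or a dummy pair is tested by resolving that pair. A pair $\{v,d(v,r)\}$ is tested by resolving the position $(r,v)$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Proof of Lemma~\ref{lem:few}}

\begin{proof}[Proof of Lemma~\ref{lem:few}]
Fix $p$ with $\mathcal E_p\ne\emptyset$. It is enough to bound the contribution of layer $p$ to $W$. The \emph{window} is the iteration of the loop of \textsc{Hard-Sequence}$(p)$ that contains the checkpoint. It is uniform among $g^{k+1}/R_p$ disjoint iterations. By \eqref{eq:U} and Markov's inequality, the algorithm makes more than
\[
T:=4(k+1)\,\tau NR_p/(\delta g)
\]
probes in the window with probability at most $\delta$. A matching has at most $N$ core edges, so this event contributes at most $\delta N$.

Let $X$ describe the copy of layer $p$ that is present in the window. Condition on the location of the checkpoint in the loops, on the algorithm's random string, and on all choices of the adversary before the window other than $X$. The bits of $X$ are still independent, with their original masses. The workspace at the start of the window is a function $\sigma(X)\in\{0,1\}^S$.

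Let $\omega$ denote the adversary's choices inside the window. They are independent of $X$, they determine the updates of the window, and they include the indices $j_p,\dots,j_P$ of the checkpoint. Let $F(X,\omega)$ be the set of realized exceptional candidates of layer $p$ whose core edges are in the algorithm's matching at the checkpoint. We take $F=\emptyset$ if the stored set is not a matching of $G$, or if more than $T$ probes were made in the window by then. It remains to bound $\Ex|F|$.

A fixed candidate $a$ is exceptional with probability at most $P/t=1/h$ over $\omega$. So for every $X$,
\[
\pi_a(X):=\Pr_\omega[a\in F(X,\omega)]\le1/h .
\]
Draw independent copies $\omega_1,\dots,\omega_h$. Since $1-(1-\pi)^h\ge h\pi/2$ for $0\le\pi\le1/h$,
\begin{equation}\label{eq:union}
\Ex\Big|\bigcup_{s=1}^hF(X,\omega_s)\Big|=\Ex\sum_a\big(1-(1-\pi_a(X))^h\big)\ge\frac h2\,\Ex|F| .
\end{equation}

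Now fix $\omega_1,\dots,\omega_h$, and define a procedure for each $\sigma\in\{0,1\}^S$. For each $s$, it starts the algorithm in state $\sigma$ and simulates the window $\omega_s$ up to the checkpoint, giving up if more than $T$ probes are needed. If it reaches the checkpoint and the stored pairs are disjoint, it probes the at most $N$ core pairs among them. By Lemma~\ref{lem:probe}, it reads mass at most $\Lambda=4\kappa\rho_ph(T+N)$.

For $\sigma=\sigma(X)$ the simulations are faithful. The final probes then read the bit of every candidate in $\bigcup_sF(X,\omega_s)$, and all these bits equal $1$. So Lemma~\ref{lem:advice} bounds the left side of \eqref{eq:union} by $S+2\Lambda$, which gives
\begin{equation}\label{eq:F}
\Ex|F|\le\frac{2S}h+16\kappa\rho_p(T+N).
\end{equation}
The first term is at most $2\delta n\le24\delta N$. Since $R_p\ge g$, the second is at most a constant times $(\tau+1)N\Delta\ell/g$, which is $o(N)$.
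\end{proof}

\begin{corollary}\label{cor:worst}
Let $\alpha>2/3$ and $S\le n^{1+o(1/\log\log n)}$. Every decremental algorithm with ratio $\alpha$ and $S$ bits of workspace has worst-case update time $n^{1-o(1)}$, even with unlimited preprocessing.
\end{corollary}
\begin{proof}
Use the blueprint with $P=1$ and $C=2$. Start with layer $1$ and all $2N$ leaf edges. After preprocessing, draw $j_1$ and delete the leaf edges of the active vertices. The result is a checkpoint graph. Treat these deletions as the window. If each takes at most $\tau\le n^{1-\xi}$ probes, then \eqref{eq:F} holds with $T=2N\tau$ and $R_1=n^{1-o(1)}$. So $\Ex W=O(\delta)N$, and we conclude as in the proof of Theorem~\ref{thm:depth}.
\end{proof}

\section{Algorithm for Theorem~\ref{thm:dec}}

We prove a slightly more general statement, which we will also use in Section~\ref{sec:full}.

\begin{lemma}\label{lem:dec}
Let a multigraph on $\nu$ vertices be given by a read-only list of length $m\ge1$, whose entries may be marked as deleted. Assume that $\nu,m\le\poly(n)$. With high probability against an adaptive adversary, \textsc{Dec-Matching} maintains a $(1-\eps)$-approximate matching under deletions. It uses $\Ot(\nu)$ bits and $\Ot(m)$ total time, including initialization.
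\end{lemma}

In particular, its initialization is a static algorithm with time $\Ot(m)$ and workspace $\Ot(\nu)$.

\paragraph*{Description of \textsc{Dec-Matching}.} We obtain ratio $1-6\eps$ for $\eps<1/10$, and then rescale $\eps$. The algorithm runs phases with targets $k=\nu,(1-\eps)\nu,(1-\eps)^2\nu,\dots$. It stops when a phase with $k\le1$ ends. With a large constant $C_0$, let
\[
R=\lceil\eps^{-1}\log_2(4m)\rceil,\qquad s=C_0R^2(k/\eps)\log n,\qquad a=\lceil\eps k/R\rceil .
\]
A phase stores a list of dual solutions. A dual $(y,z)$ \emph{misses} an edge $e$ if $yz(e)<1-\eps$. The \emph{class} of an edge is the number of stored duals that miss it, and an edge of class $c$ has \emph{weight} $2^c$. To \emph{draw} $H_c$, we select every list position independently with probability $\min\{1,2^cs/m\}$, skipping from one selected position to the next. We keep the selected live edges of class $c$.

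\begin{algorithm}[H]
\caption{One phase of \textsc{Dec-Matching}, with target $k$}
\begin{algorithmic}[1]
\State Empty the list of duals.
\For{$R$ rounds}
\State Draw $H_0,\dots,H_{R-1}$.
\State $(M,y,z)\gets\textsc{Static-Match}(\bigcup_cH_c,\eps)$. \label{line:static}\Comment{$H_c$ retains its deleted edges.}
\If{$|M|\ge(1-4\eps)k$}
\State Output the live edges of $M$, and process deletions until some $H_c$ has $a$ deleted edges.
\State Draw this $H_c$ again and go to line~\ref{line:static}.
\EndIf
\State Append $(y,z)$ to the list of duals.
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:dec}]
When a dual is appended, the sample has no matching of size $(1-4\eps)k/(1-\eps)$. By Lemma~\ref{lem:static}, the dual has objective at most $(1+\eps)(1-4\eps)k/(1-\eps)\le(1-\eps)^2k$. This has two consequences. First, by weak duality, the edges that it does not miss contain no matching larger than $(1-\eps)k$. Second, its support has total size $O(k/\eps)$, so it belongs to a fixed family of $n^{O(k/\eps)}$ duals.

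Consider one draw of $H_c$, conditioned on the entire past. Fix a dual in the family that misses live class-$c$ edges of total weight more than $m/R^2$. The probability that none of these edges is sampled is at most $e^{-s/R^2}$. Take a union bound over the family and over the polynomially many draws. With high probability, every dual that misses no edge of $H_c$ misses weight at most $m/R^2$ in class $c$. Later deletions preserve this statement.

Appending a dual doubles the weights of the edges that it misses. So it raises the total weight of the live edges by at most $m/R$, and this total stays at most $2m$ throughout the phase.

Suppose that a matching $M^*$ of size at least $k$ is live at the end of the phase. Each of the $R$ duals misses at least $\eps|M^*|$ of its edges. Then some edge has weight at least $2^{\eps R}\ge4m$, which is impossible. So $\mu<k$ when the phase ends. In particular, $\mu\le k/(1-\eps)$ during the phase with target $k$, and no edge is left when the algorithm stops. Between updates, the samples contain at most $R(a-1)\le\eps k$ deleted edges. The output therefore has size at least $(1-5\eps)k\ge(1-6\eps)\mu$.

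\textbf{Space and running time.} Class $c$ has at most $2m/2^c$ edges, so $|H_c|=O(s)$ with high probability. The samples and the duals thus take $\Ot(k)$ bits. A vertex lies in $O(1/\eps)$ odd sets of each dual, so the class of an edge is computed in time $\Ot(1)$.

The initial draws of a round take time $\Ot(m)$. Drawing $H_c$ again and rerunning line~\ref{line:static} takes time $\Ot(2^cs)$. This happens at most $2m/(2^ca)$ times in a round, because each time $a$ edges of class $c$ have been deleted. The product is $\Ot(ms/a)=\Ot(m)$. There are $\Ot(1)$ classes, rounds and phases.
\end{proof}

\section{Algorithms for Theorem~\ref{thm:upper}}\label{sec:full}

We reduce parts (a) and (b) to the following lemma, which allows an additive error.

\begin{lemma}\label{lem:epoch}
Let a bipartite multigraph on $\nu=\Ot(m_0)$ vertices be given by a read-only list of length at most $2m_0\le\poly(n)$. Suppose that it undergoes $U$ updates, each of which appends or marks an entry. Let $1/\delta=\Ot(1)$. With $\Ot(\nu)$ bits of workspace, and with high probability against an adaptive adversary, we can maintain
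\begin{enumerate}
\item a matching of size at least $\frac12\mu-\delta\nu$, in total time $\Ot(m_0+U)$;
\item a matching of size at least $\frac23\mu-\delta\nu$, in total time $\Ot\big((m_0+U)(1+\sqrt{m_0/\nu})\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
For (c) we recompute lazily, as in \cite{GP13}. Compute a $(1-\eps)$-approximate matching $M$ with Lemma~\ref{lem:dec}, and keep its live edges for the next $1+\lfloor\eps|M|\rfloor$ updates. The ratio is $1-O(\eps)$. Since $|\cL|\le2m\le4n\mu(G)$, the amortized time is $\Ot(n)$.

For (a) and (b) we use vertex sparsification \cite{AKL16,Kis22}. For each power of two $k\le n$, let $\nu_k=2\lceil50k/\eps\rceil$. At the start we draw and store $\lambda=O(\eps^{-1}\log n)$ random maps for each $k$. Each map sends each side of the graph to its own $\nu_k/2$ buckets. This takes $\Ot(n)$ bits and a one-time cost of $\Ot(n)$.

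Fix a set $M$ of disjoint left--right pairs with $k\le|M|<2k$, and expose one map on its endpoints in turn. Each endpoint lands in an occupied bucket with probability at most $\eps/25$. So the probability of $i=\lceil\eps k\rceil$ or more such collisions is at most $\binom{4k}{i}(\eps/25)^i\le2^{-\eps k}$. There are at most $n^{4k}$ sets $M$. Hence, with high probability, every $M$ has a map under which $(1-\eps)|M|$ of its pairs use distinct buckets. This event does not depend on the updates.

Divide the updates into \emph{epochs}. An epoch begins with $m_0=\max\{1,|\cL|\}$, and ends at a purge or when $|\cL|$ would exceed $2m_0$. An epoch that ends has either seen at least $m_0$ insertions or purged more than $m_0/2$ entries. So the sum of $m_0$ over all epochs is linear in the number of updates.

In each epoch, for every $k\in[m_0/(4n),2m_0]$ and each of its maps, we run Lemma~\ref{lem:epoch} with $\delta=\eps^2/102$ on the multigraph obtained by contracting the buckets. Its list is read from $\cL$. A matching of this multigraph is a matching of $G$, and we output the largest one.

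If $G$ has an edge, then $m_0/(2n)\le m/n\le\mu(G)\le2m_0$. So the value $k$ with $k\le\mu(G)<2k$ is in use. One of its multigraphs has a matching of size $(1-\eps)\mu(G)$, and $\delta\nu_k\le\eps\mu(G)$. This gives the ratios $1/2-O(\eps)$ and $2/3-O(\eps)$, and we rescale $\eps$. There are $\Ot(1)$ instances, each with $\nu_k=\Ot(n)$ and $m_0/\nu_k=O(n)$. The time and space bounds follow.
\end{proof}

\subsection{Ingredients for Lemma~\ref{lem:epoch}}

Let $\gamma=\delta/(C_1\log n)$ for a large constant $C_1$. Put $\beta=\lceil12/\gamma^2\rceil$ and $Q=1+\lceil4/\gamma^2\rceil$. A \emph{block} is an interval of the list. We describe a data structure for one block, given \emph{base degrees} $b(v)\in\{0,\dots,\beta-1\}$. For a multiset $H$ of edges with degrees $d$, write $D=b+d$ and
\[
\Phi(d)=\sum_v\big(\beta\, d(v)-D(v)^2\big).
\]

\paragraph*{Description of \textsc{Build}.} Start with $H=\emptyset$ and make passes over the live edges of the block. If the current edge $uv$ has $D(u)+D(v)\le\beta-2$, add a copy of it to $H$. Then, as long as some copy $u'v'\in H$ has $D(u')+D(v')\ge\beta+2$, remove that copy. Stop after a pass that makes at most $\nu/\beta$ changes. The endpoints of the copies added or removed in this last pass are \emph{bad}.

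\begin{lemma}\label{lem:build}
On a block of length $L$, \textsc{Build} uses $\Ot(L+\nu)$ time and $\Ot(\nu)$ bits. At its end:
\begin{enumerate}
\item $D(v)\le\beta-1$ for all $v$, and hence $|H|\le\beta\nu/2$;
\item $D(u)+D(v)\le\beta+1$ for every $uv\in H$;
\item at most $2\nu/\beta$ vertices are bad, and $D(u)+D(v)\ge\beta-1$ for every live edge $uv$ of the block with no bad endpoint.
\end{enumerate}
\end{lemma}
\begin{proof}
Items (a) and (b) follow from the two rules. If $uv$ has no bad endpoint, then $D(u)+D(v)$ was constant during the last pass and $uv$ was not added, which gives (c). Every change raises $\Phi$ by at least $2$, and $|\Phi|\le\beta^2\nu$. So there are at most $\beta^2\nu$ changes and at most $\beta^3+1$ passes. After an addition, only the $O(\beta)$ copies at its endpoints need to be checked.
\end{proof}

\paragraph*{Freezing the degrees.} After \textsc{Build}, we keep $H$ and $d$ fixed. We maintain a multiset $H'$ of live edges of the block, with degrees at most $d$, whose size is at least a $(1-\gamma/2)$ fraction of the largest possible. To do so, replace each vertex $v$ by $d(v)$ copies, replace each edge by all edges between the copies of its endpoints, and run \textsc{Dec-Matching}. The list of this multigraph is simulated with $\beta^2$ entries for each entry of the block, the unused ones being marked from the start. The total time is $\Ot(L+\nu)$.

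As soon as $|H'|<|H|-\gamma\beta\nu$, we call \textsc{Build} again and restart \textsc{Dec-Matching}. Right after a build, $H$ itself is feasible, so $|H'|\ge(1-\gamma/2)|H|$. Between updates we therefore always have
\begin{equation}\label{eq:frozen}
|H'|\ge|H|-\gamma\beta\nu .
\end{equation}

\begin{lemma}\label{lem:rebuild}
While the block and the base degrees stay the same, \textsc{Build} is called at most $Q$ times.
\end{lemma}
\begin{proof}
Let $(H,d)$ and $(H^+,d^+)$ come from consecutive calls, and let $D=b+d$. Then
\[
\Phi(d^+)-\Phi(d)=2\sum_{uv\in H^+}\big(\beta-D(u)-D(v)\big)-2\sum_{uv\in H}\big(\beta-D(u)-D(v)\big)-\|d^+-d\|_2^2 .
\]
All edges of $H^+$ were live at the earlier call, and at most $2\nu$ of them touch a vertex that was bad in that call. By Lemma~\ref{lem:build}, the first term is at most $2|H^+|+4\beta\nu\le5\beta\nu$. The second, with its sign, is at most $2|H|\le\beta\nu$.

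At the later call, every multiset of live edges with degrees at most $d$ has size at most $|H'|+\gamma\beta\nu/4<|H|-\gamma\beta\nu/2$. On the other hand, removing $\sum_v\max\{0,d^+(v)-d(v)\}$ or fewer copies from $H^+$ gives such a multiset, of size at least $|H|-\|d^+-d\|_1/2$. So $\|d^+-d\|_1\ge\gamma\beta\nu$, and $\|d^+-d\|_2^2\ge\gamma^2\beta^2\nu$ by Cauchy--Schwarz.

Thus $\Phi$ drops by at least $\gamma^2\beta^2\nu-6\beta\nu\ge\gamma^2\beta^2\nu/2$. Since $|\Phi|\le\beta^2\nu$, this happens at most $4/\gamma^2$ times.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:epoch}}

\paragraph*{The algorithm.} We use integers $m_0\ge g_1>\dots>g_P$.
\begin{enumerate}
\item For ratio $1/2$, they are all the numbers $\lceil\gamma\nu\rceil(2Q)^i$, with $i\ge0$, that do not exceed $m_0$. So $P=O(\log n)$.
\item For ratio $2/3$, we take $P=1$ and $g_1=\lfloor\sqrt{m_0\nu}\rfloor$ if $\nu\le m_0$, and $P=0$ otherwise.
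\end{enumerate}
Let $t_p$ be the current length of the list, rounded down to a multiple of $g_p$, and let $t_0=0$. Block $p$ consists of the positions in $(t_{p-1},t_p]$. The positions after $t_P$ form the \emph{tail}.

Block $p$ runs the structure above, with multisets $H_p,H'_p$, degrees $d_p$ and base degrees $\sum_{q<p}d_q$. It is \emph{reset}, meaning built from scratch, at the start, whenever $t_p$ changes, and whenever block $p-1$ calls \textsc{Build}. A change of $t_{p-1}$ is also a change of $t_p$, since $g_p$ divides $g_{p-1}$. So the block and its base degrees stay the same between resets.

Let $J$ consist of $\bigcup_pH'_p$ and the live edges of the tail. Once every $\lceil\gamma\nu\rceil$ updates, we compute a $(1-\gamma)$-approximate matching of $J$ with Lemma~\ref{lem:dec}, reading the tail directly from the list. In between, we output the live edges of this matching. This loses only an additive $O(\gamma\nu)$, so it suffices to bound $\mu(J)$. We then choose $C_1$ so that all additive errors total at most $\delta\nu$.

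\begin{proof}[Proof of Lemma~\ref{lem:epoch}(a)]
The tail has at most $2\gamma\nu$ entries. Take a maximum matching, and drop its edges that lie in the tail or touch a bad vertex of some block. By Lemma~\ref{lem:build}(c), the endpoints of each remaining edge have total degree at least $\beta-1$ in $\bigcup_pH_p$. Hence
\[
2\sum_p|H_p|\ge(\beta-1)(\mu-2\gamma\nu-2P\nu/\beta).
\]
The multigraph $\bigcup_pH'_p$ has maximum degree at most $\beta-1$. By \eqref{eq:frozen} and K\H{o}nig's theorem,
\[
\mu(J)\ge\frac{\sum_p|H_p|-P\gamma\beta\nu}{\beta-1}\ge\frac\mu2-(3P+1)\gamma\nu .
\]

\textbf{Running time.} Let $r_p$ be the number of calls to \textsc{Build} by block $p$, with $r_0=0$. The block is reset at most $3m_0/g_p+r_{p-1}$ times. By Lemma~\ref{lem:rebuild}, $r_p\le Q(3m_0/g_p+r_{p-1})$. Since $g_{p-1}=2Qg_p$, induction gives $r_p\le6Qm_0/g_p$.

Block $p$ has length at most $4Qg_p$, and $\nu\le g_p/\gamma$. So each build, with the run of \textsc{Dec-Matching} that follows it, takes time $\Ot(g_p)$. The total is $\Ot(m_0)$. Recomputing the output takes time $\Ot(\nu)$, which is $\Ot(1)$ per update. Each of the $P$ blocks uses $\Ot(\nu)$ bits.
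\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:epoch}(b)]
If $P=0$, then $J$ is the whole multigraph and its list has length $O(\nu)$, so the claim is immediate. Let $P=1$, and drop the subscript. We adapt the analysis of edge-degree constrained subgraphs in \cite{BS15,AB19}. The edges of $H'$ need not satisfy Lemma~\ref{lem:build}(b), so we show that they do so on average.

Let $K$ be a minimum vertex cover of $J$, so that $|K|=\mu(J)$. A maximum matching of the whole multigraph has $s\ge\mu-|K|-2\nu/\beta$ edges that avoid both $K$ and the bad vertices. They all lie in the block. Let $A$ be the set of their $2s$ endpoints, and let $F$ be the multiset of edges of $H'$ that touch $A$. Each edge of $F$ has its other endpoint in $K$. By Lemma~\ref{lem:build}(c) and \eqref{eq:frozen},
\begin{equation}\label{eq:f}
|F|\ge(\beta-1)s-2\gamma\beta\nu\ge\beta(s-3\gamma\nu).
\end{equation}

For a multiset $I$ of edges, let $\Sigma(I)=\sum_{uv\in I}(d(u)+d(v))$. The degrees of $H'$ are at most those of $H$, so $\Sigma(H')\le\Sigma(H)\le(\beta+1)|H|$. At least $|H|-\gamma\beta\nu-|F|-2\nu$ edges of $H'\setminus F$ have no bad endpoint, and each of them contributes at least $\beta-1$. Therefore
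\[
\Sigma(F)\le2|H|+\beta(\gamma\beta\nu+|F|+2\nu)\le\beta|F|+2\gamma\beta^2\nu .
\]
In the other direction, $x^2\ge\beta x-\beta^2/4$ gives
\[
\Sigma(F)\ge\sum_{v\in A\cup K}\deg_F(v)^2\ge2\beta|F|-\frac{\beta^2}4(2s+|K|).
\]
Together these yield $|F|/\beta\le s/2+|K|/4+2\gamma\nu$. With \eqref{eq:f} we get $s\le|K|/2+10\gamma\nu$. Hence $\mu\le\frac32\mu(J)+11\gamma\nu$, as required.

\textbf{Running time.} There are at most $3Qm_0/g_1$ builds, each costing $\Ot(m_0)$. This totals $\Ot(m_0\sqrt{m_0/\nu})$. The tail has fewer than $g_1$ entries. So recomputing the output takes $\Ot(\nu)$ bits and time $\Ot(\nu+g_1)$, which is $\Ot(\sqrt{m_0/\nu})$ per update.
\end{proof}

\end{document}
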